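\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Q}{\mathsf{Q}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\RHMC}{\textsf{RHMC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mmse}{mmse}

\title{Hamiltonian Billiard Algorithms for Sampling:\\
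Accelerated Rates in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study \emph{randomized Hamiltonian Monte Carlo} (\RHMC) on polyhedra, where
trajectories reflect off the facets and can be followed without discretization
error. \RHMC\ is known to be accelerated when its cost is measured by integration
time. We show that it remains accelerated when its cost is measured in arithmetic
operations, with no polynomial loss in the dimension. From a warm start, it samples
an isotropic polytope $\{Ax\le b\}$ in time $\tO(\nnz(A))$, nearly linear in the
input. It also samples strongly log-concave densities
$\exp(-\sum_i\phi_i(\ip{a_i}{x}))$, such as logistic regression posteriors, in time
$\tO(\nnz(A)\sqrt\kappa)$, which is the cost of Nesterov's method for finding their
mode. With no warm start and no rounding assumption, we estimate the volume of a
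polytope with $m$ facets in $\R^d$ to relative error $\eps$ in time
$\tO(md^2/\eps^2)$. The earlier bounds known to us are at least $md^3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Momentum reduces the cost of convex optimization from $\kappa$ to $\sqrt\kappa$
gradient evaluations, where $\kappa$ is the condition number. The natural way to
bring momentum to sampling is randomized Hamiltonian Monte Carlo
(\RHMC)~\cite{BS17}, which draws a Gaussian velocity and follows the Hamiltonian flow
for a random time. Fu and Wibisono~\cite{FW25} showed that its optimization analogue
has Nesterov's complexity, both as a flow and as an algorithm. They pointed out that
the algorithmic statement was missing for \RHMC\ itself.

The flow is now well understood. It is accelerated in
$\chi^2$-divergence~\cite{LW22}, also on convex domains~\cite{EL24}, and in KL
divergence~\cite{MSWW26}. These results count integration time and assume that the
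flow is given. Simulating it is expensive, because numerical errors accumulate over
coordinates and along a long trajectory. A different process, the proximal bouncy
particle sampler, attains $\tO(\sqrt\kappa\,d^{1/4})$ gradient evaluations for smooth
targets from a warm start~\cite{CCLZ26}.

The gap is wider for the classical test case, the uniform distribution on a polytope
with $m$ facets in $\R^d$. Even in isotropic position and from a warm start, the
ball walk takes $\tO(d^2)$ steps, and its best implementation takes time
$\tO(md^2)$ per sample~\cite{MV19,Kla23}. This leads us to ask:
\begin{center}
\emph{Can \RHMC\ reach its accelerated rate at the cost of one pass over the input
per unit of time?}
\end{center}
We show that it can for polytopes and for sums of ridge functions. Our contributions
are the following.
\begin{itemize}
\item We simulate the reflected Hamiltonian flow exactly, with high probability, by
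an algorithm that looks at each constraint only a polylogarithmic number of times
per unit of time. From a warm start, \RHMC\ then samples a polytope in time
$\tO(\nnz(A)\sqrt\kappa)$, where $\kappa=O(1)$ in isotropic position
(Theorem~\ref{thm:warm}).
\item We obtain the same bound for strongly convex potentials
$\sum_i\phi_i(\ip{a_i}{x})$ with smooth or Lipschitz losses
(Theorem~\ref{thm:ridge}). This class contains the regularized logistic regression
objective tested in~\cite{FW25}.
\item For an arbitrary polytope and no warm start, we produce the first sample in
time $\tO(md^2)$, each further sample in time $\tO(md)$, and the volume in time
$\tO(md^2/\eps^2)$ (Theorem~\ref{thm:volume}). At constant accuracy, the volume thus
costs as much as Gaussian elimination on $A$, up to logarithms.
\end{itemize}

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Task & Earlier bound & This work\\
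\midrule
Sample an isotropic polytope, warm start & $md^2$~\cite{MV19,Kla23} & $\nnz(A)$\\
Sample a smooth ridge sum, warm start & $\nnz(A)\sqrt\kappa\,d^{1/4}$~\cite{CCLZ26}
 & $\nnz(A)\sqrt\kappa$\\
Volume of an arbitrary polytope & at least $md^3$~\cite{LV18,JLLV21} & $md^2$\\
\bottomrule
\end{tabular}
\caption{Arithmetic cost at constant accuracy, up to logarithmic factors.}
\end{table}

\paragraph{Organization}
Section~\ref{sec:prelim} fixes notation and reviews the reflected flow.
Section~\ref{sec:flow} gives its convergence rate. Section~\ref{sec:lazy} turns it
into an algorithm, Section~\ref{sec:volume} treats cold starts and volume, and
Section~\ref{sec:conclusion} discusses limitations. Related work and all proofs are
in the appendices.

\section{Preliminaries and reviews}\label{sec:prelim}

\subsection{Notations}
We write $\|\cdot\|$ for the Euclidean and operator norms, $\mathbb B(x,r)$ for a
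Euclidean ball, and $\nnz(A)$ for the number of nonzero entries of a matrix $A$ with
rows $a_i$. No row or column of $A$ is zero. The letters $c,C$ denote positive
universal constants, and $\tO$ hides polylogarithmic factors in all parameters,
including $1/\eps$. We identify distributions with their densities. The Poincar\'e
constant $C_P(\nu)$ is the least number such that
$\Var_\nu\varphi\le C_P(\nu)\,\E_\nu\|\nabla\varphi\|^2$ for all $\varphi$, and
$L^2_0(\nu)$ is the space of mean-zero functions. A law is \emph{warm} for $\nu$ if
its density with respect to $\nu$ is bounded by a fixed constant. TV means total
variation distance.

We count operations on real numbers. Arithmetic, comparison, rounding to a grid,
elementary functions, and drawing a uniform or Gaussian number each have unit cost.

\paragraph{Problem setting.}
A \emph{polyhedral target} is a probability distribution
\begin{equation}\label{eq:target}
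\nu\propto e^{-V}\mathbf 1_K,\qquad
V(z)=\tfrac q2\|z\|^2+\ip gz,\qquad
K=\{z\in\R^D: c_i(z)\ge0,\ i\in[m]\},
\end{equation}
where $q\ge0$, $K$ has nonempty interior, and each $c_i$ is concave and piecewise
affine with locally finitely many pieces. We call $c_i(z)$ the \emph{slack} of
constraint $i$. If $c_i$ depends on $n_i$ coordinates, the \emph{size} of the target
is $N=D+\sum_in_i$.

\subsection{Hamiltonian flow with reflections}
In the interior of $K$ the flow solves $\dot z=v$, $\dot v=-\nabla V(z)$. At a facet
with unit normal $n$, the velocity is replaced by $v-2\ip vn n$. We call this event a
\emph{collision}. The following lemma is classical; see
Appendix~\ref{app:flow}.

\begin{lemma}[Conservation]\label{lem:conserve}
For almost every initial state, the flow exists for all time and has finitely many
collisions in each bounded time interval. Each collision is transversal and lies in
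the relative interior of a facet. The flow is time-reversible and preserves
$\nu\otimes\N(0,I)$. In stationarity, the expected number of collisions per unit of
time in a set $\Gamma\subseteq\partial K$ is $(2\pi)^{-1/2}\int_\Gamma\nu\,\rmd S$.
\end{lemma}

\section{Randomized Hamiltonian flow for sampling}\label{sec:flow}

\begin{algorithm}[H]
\caption{\textbf{Randomized Hamiltonian Monte Carlo} (\RHMC)}\label{alg:rhmc}
\begin{algorithmic}[1]
\State Given $z_0\in K$ and $\lambda$ with $\Cov(\nu)\preceq\lambda I$, set
$\gamma=(\lambda\log 2D)^{-1/2}$.
\For{$k=0,1,\dots$}
\State Draw $v\sim\N(0,I)$ and an exponential time $\tau$ with mean $1/\gamma$.
\State Run the reflected flow from $(z_k,v)$ for time $\tau$, and let $z_{k+1}$ be
the final position.
\EndFor
\end{algorithmic}
\end{algorithm}

Let $\Q$ be the transition kernel of one step.

\begin{theorem}\label{thm:gap}
For every polyhedral target with $\Cov(\nu)\preceq\lambda I$, the kernel $\Q$ is
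$\nu$-reversible and $\|\Q\|_{L^2_0(\nu)}\le1-c$.
\end{theorem}

A warm start is therefore within $\eps$ of $\nu$ in TV after $O(\log(1/\eps))$ steps,
and it stays warm throughout. The total integration time is $\tO(\sqrt\lambda)$,
whereas a diffusion needs time of order $\lambda$. Theorem~\ref{thm:gap} is not new in
substance: it is a version of the results of~\cite{LW22,EL24}. We give a short proof
that covers corners in Appendix~\ref{app:flow}.

\section{Lazy simulation of the flow}\label{sec:lazy}

In an isotropic polytope the particle can collide about $d$ times per unit of time.
Searching all facets after every collision would cost $md^2$ and would cancel the
gain from momentum. But although the particle has speed about $\sqrt d$, its velocity
is Gaussian at every instant, so each slack changes at speed about $1$. A constraint
with slack $s$ can be ignored for a time of about $s$, whatever the other collisions
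do in the meantime.

\paragraph{Algorithm.}
Between collisions, each coordinate follows its own explicit trajectory. We store,
for each coordinate, its position and velocity at the last time it was changed.
Advancing the clock then costs $O(1)$. Evaluating $c_i$, or reflecting off it,
touches only $n_i$ coordinates. Algorithm~\ref{alg:lazy} has two parameters, a speed
limit $B$ and a resolution $u_0$.

\begin{algorithm}[H]
\caption{\textsf{Advance}$(t,h,S)$: run the flow on $[t,t+h]$ with candidate set $S$}
\label{alg:lazy}
\begin{algorithmic}[1]
\State $S'\gets\{i\in S: c_i(z_t)\le Bh\}$
\If{$S'=\emptyset$}
\State Move the clock to $t+h$.
\ElsIf{$Bh\le u_0$}
\State Find the next hitting time of each $i\in S'$ under the free flow.
\State Reflect at the earliest one, and repeat until time $t+h$.
\Else
\State \textsf{Advance}$(t,h/2,S')$, then \textsf{Advance}$(t+h/2,h/2,S')$.
\EndIf
\end{algorithmic}
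\end{algorithm}

For affine $c_i$, the hitting time solves a quadratic equation if $q=0$, and an
equation $\alpha_0+\alpha_1\cos(\sqrt q\,t)+\alpha_2\sin(\sqrt q\,t)=0$ if $q>0$.
It is therefore found in time $O(n_i)$.

We call a density $\nu$ on $K$ \emph{$r$-regular} if, for
$(z,v)\sim\nu\otimes\N(0,I)$ and all $i\in[m]$ and $u>0$,
\begin{equation}\label{eq:regular}
\E\,e^{|\ip{\nabla c_i(z)}{v}|}\le3,\qquad
\nu(c_i\le u)\le\frac ur,\qquad
\int_{\partial K\cap\{c_i\le u\}}\nu\,\rmd S\le\frac1r\Big(1+\frac{(m+D)u}{r}\Big).
\end{equation}
The three conditions control the speed of a slack, the time spent near a constraint,
and the number of collisions with \emph{any} facet while near that constraint.

\begin{proposition}\label{prop:lazy}
Let $\nu$ be an $r$-regular polyhedral target. Let $0<u_0\le r/(m+D)$,
$\delta\in(0,\frac12)$ and $B=C\log\big(\frac m\delta(2+T/u_0)\big)$. Start from a warm
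position and an independent Gaussian velocity. There is an event of probability
$1-O(\delta)$ on which \textsf{\em Advance}$(0,T,[m])$ computes the flow exactly, and
the expected number of times it processes constraint $i$ on this event is
$O(1+B^2T/r)$.

The same holds on average over a random potential $V$, if the start is drawn from
the corresponding target and the mixture of the targets is $r$-regular.
\end{proposition}

One step of \RHMC\ therefore has expected cost
\begin{equation}\label{eq:step}
\tO\big(N(1+\sqrt\lambda/r)\big),
\end{equation}
provided that processing constraint $i$ costs $O(n_i)$.

\subsection{Accelerated running times of \RHMC}

\subsubsection{For polytopes}

\begin{theorem}\label{thm:warm}
Let $\nu\propto e^{-\ip gx}$ on the polyhedron $\{x:Ax\le b\}$, and let $\mu$ be its
mean. Suppose we are given $\rho$ and $\lambda$ such that the polyhedron contains
$\mathbb B(\mu,\rho)$ and $\Cov(\nu)\preceq\lambda I$. Put
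$\kappa=\max(1,\lambda/\rho^2)$. From a warm start, \RHMC\ returns a point within $\eps$
of $\nu$ in TV in expected time
\[
\tO\big(\nnz(A)\sqrt\kappa\big).
\]
If $\nu$ is isotropic, then we may take $\kappa=O(1)$.
\end{theorem}

The theorem assumes nothing about the angles between facets, and it allows
redundant constraints. The proof is in Appendix~\ref{app:warm}.

\subsubsection{For sums of ridge functions}

Consider $f(x)=\sum_{i=1}^m\phi_i(\ip{a_i}x)$. Each $\phi_i:\R\to\R$ is convex, can be
evaluated at unit cost, and has subgradients that satisfy
\begin{equation}\label{eq:loss}
|\phi_i'(s)-\phi_i'(t)|\le2+|s-t|.
\end{equation}
This covers $1$-smooth losses, $1$-Lipschitz losses, and the sum of one of each.

\begin{theorem}\label{thm:ridge}
Assume \eqref{eq:loss}. Suppose we are given $\alpha$ and $L$ such that $f$ is
$\alpha$-strongly convex and $\|A\|^2\le L$, and put $\kappa=L/\alpha$. From two
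independent draws of a warm start for $\pi\propto e^{-f}$, \RHMC\ on a lifted target
returns a point within $\eps$ of $\pi$ in TV in expected time
\[
\tO\big(\nnz(A)\sqrt\kappa\big).
\]
\end{theorem}

The proof is in Appendix~\ref{app:ridge}.

\begin{example}[Logistic regression]
Let $f(x)=\sum_i\log(1+e^{-\ip{w_i}x})+\frac\alpha2\|x\|^2$, with data matrix $W$. Take
the rows $w_i/2$ with loss $\log(1+e^{-2t})$, and the rows $\sqrt\alpha\,e_j$ with loss
$t^2/2$. Then $L=\|W\|^2/4+\alpha$ is the usual smoothness constant. One sample costs
as much as $\tO(\sqrt\kappa)$ gradient evaluations. This matches Nesterov's method,
and the Hamiltonian descent algorithm of~\cite{FW25}, on the same function.
\end{example}

\subsection{Discussion}
Since the flow is simulated exactly, there is no stepsize, no bias and no Metropolis
filter. This is why the dimension enters only through $\nnz(A)$ and logarithms.

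\paragraph{Proof Sketch.}
Fix a dyadic level of the recursion, with intervals of length $h$. There are $T/h$
such intervals, and constraint $i$ survives each with probability $O(Bh/r)$. Every
level therefore examines it $O(BT/r)$ times. The delicate point is the bottom level,
where every collision forces us to revisit all nearby constraints. We bound the
collision rate in a thin slab along each facet by the divergence theorem. For
Theorem~\ref{thm:ridge}, we replace each loss by a particle that bounces under
gravity on the graph of that loss.

\section{Rounding and volume computation}\label{sec:volume}

We now remove both the warm start and the dependence on $\kappa$ for polytopes.

\begin{theorem}\label{thm:volume}
Let $P=\{x\in\R^d:Ax\le b\}$ have $m$ constraints, and suppose we are given $r_0$ and
$R$ with $\mathbb B(0,r_0)\subseteq P\subseteq\mathbb B(0,R)$. Let $\eps\in(0,\frac12)$. In
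the bounds below, $\tO$ also hides logarithms of $R/r_0$.
\begin{enumerate}
\item In expected time $\tO(md^2+nmd)$, one can output $n$ points whose joint law is
within $\eps$ in TV of a sequence $X_1,\dots,X_n$ with the following properties. Each
$X_s$ is uniform on $P$, and for all square-integrable $\varphi$ and $\psi$, the
correlation of $\varphi(X_s)$ and $\psi(X_t)$ is at most $\eps^{|s-t|}$ in absolute
value.
\item In expected time $\tO(md^2/\eps^2)$, one can output a number that lies in
$(1\pm\eps)\vol(P)$ with probability at least $3/4$.
\end{enumerate}
\end{theorem}

The algorithm has three stages.

\paragraph{Annealing.}
We move a few particles through $\tO(\sqrt d)$ distributions. In each phase their
slacks determine an ellipsoid in whose geometry $\kappa=O(d)$. A phase then costs
$\tO(md\cdot\sqrt d)$, and no covariance has to be estimated.

\paragraph{Rounding.}
Stage $j$ uses about $2^j$ samples to reduce $\kappa$ to about $d/2^j$. Because the
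cost of a sample grows only like $\sqrt\kappa$, every stage costs $\tO(md^2)$.

\paragraph{Volume.}
The logarithm of the volume is the entropy of a uniform point $X$. We recover it
from the error of estimating $X$ under Gaussian noise, as in
Algorithm~\ref{alg:volume}. The posteriors average to the uniform distribution, so
they inherit its bound on the simulation cost. Each posterior chain also starts in
stationarity.

\begin{algorithm}[H]
\caption{\textbf{Volume of a rounded polytope}}\label{alg:volume}
\begin{algorithmic}[1]
\State Given a uniform point $X_0$, choose $\eta$ and $J$. Set $t_j=(1+\eta)^j-1$.
\For{$j=1,\dots,J$}
\State Obtain $X_j$ from $X_{j-1}$ by one step of \RHMC\ for the uniform distribution.
\State Draw $Y_j\sim\N(X_j,I/t_j)$.
\State Obtain $X_j'$ from $X_j$ by $\tO(1)$ steps of \RHMC\ for
$e^{-t_j\|x-Y_j\|^2/2}\mathbf 1_P$, with $\lambda=1/t_j$.
\EndFor
\State \Return $\exp\Big(\frac14\sum_j(t_j-t_{j-1})\|X_j-X_j'\|^2
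+\frac d2\log\frac{2\pi e}{t_J}\Big)$
\end{algorithmic}
\end{algorithm}

The two parts of Theorem~\ref{thm:volume} are proved in Appendices~\ref{app:round}
and~\ref{app:volume}.

\section{Conclusion}\label{sec:conclusion}

For polytopes and sums of ridge functions, the acceleration of \RHMC\ is a statement
about running time, and it costs only logarithms in the dimension. It lowers the
time for computing the volume of a polytope by at least a factor of $d$, up to
logarithms.

Our results have limitations. They use the structure of the target, so they do not
settle the question of~\cite{FW25} for a potential given only by a gradient oracle.
They are stated for real arithmetic, and we have not analyzed bit complexity.
Successive samples are weakly correlated rather than independent. The annealing
stage uses fast matrix multiplication, and with classical multiplication it costs
$\tO(md^{5/2})$.

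The main open problem is to remove the warm start from Theorems~\ref{thm:warm}
and~\ref{thm:ridge} at no extra cost. The KL bound of~\cite{MSWW26} suggests that
the flow mixes fast enough. What is missing is a bound on the simulation cost far
from equilibrium.

\begin{thebibliography}{99}\small
\bibitem{BS17} N. Bou-Rabee and J. M. Sanz-Serna. Randomized Hamiltonian Monte Carlo.
\emph{Ann. Appl. Probab.}, 2017.
\bibitem{BL76} H. Brascamp and E. Lieb. On extensions of the Brunn--Minkowski and
Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.}, 1976.
\bibitem{CFPT23} A. Chalkis, V. Fisikopoulos, M. Papachristou and E. Tsigaridas.
Truncated log-concave sampling for convex bodies with reflective Hamiltonian Monte
Carlo. \emph{ACM Trans. Math. Software}, 2023.
\bibitem{CCLZ26} F. Chen, S. Chewi, J. Lu and M. S. Zhang. Accelerated high-accuracy
sampling from a warm start via the proximal bouncy particle sampler.
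arXiv:2609.06905, 2026.
\bibitem{CCLY19} M. B. Cohen, B. Cousins, Y. T. Lee and X. Yang. A near-optimal
algorithm for approximating the John ellipsoid. \emph{COLT}, 2019.
\bibitem{CW90} D. Coppersmith and S. Winograd. Matrix multiplication via arithmetic
progressions. \emph{J. Symbolic Comput.}, 1990.
\bibitem{CFM04} D. Cordero-Erausquin, M. Fradelizi and B. Maurey. The (B) conjecture
for the Gaussian measure of dilates of symmetric convex sets and related problems.
\emph{J. Funct. Anal.}, 2004.
\bibitem{CFS82} I. Cornfeld, S. Fomin and Ya. Sinai. \emph{Ergodic Theory}. Springer, 1982.
\bibitem{CV18} B. Cousins and S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms
for volume and Gaussian volume. \emph{SIAM J. Comput.}, 2018.
\bibitem{DFK91} M. Dyer, A. Frieze and R. Kannan. A random polynomial-time algorithm
for approximating the volume of convex bodies. \emph{J. ACM}, 1991.
\bibitem{EL24} A. Eberle and F. L\"orler. Space-time divergence lemmas and optimal
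non-reversible lifts of diffusions on Riemannian manifolds with boundary.
Preprint, 2024.
\bibitem{FMW16} M. Fradelizi, M. Madiman and L. Wang. Optimal concentration of
information content for log-concave densities. \emph{High Dimensional Probability
VII}, 2016.
\bibitem{FW25} Q. Fu and A. Wibisono. Hamiltonian descent algorithms for
optimization: accelerated rates via randomized integration time.
arXiv:2505.12553, 2025.
\bibitem{GKV24} K. Gatmiry, J. Kelner and S. Vempala. Sampling polytopes with
Riemannian HMC: faster mixing via the Lewis weights barrier. \emph{COLT}, 2024.
\bibitem{GW10} J. Goodman and J. Weare. Ensemble samplers with affine invariance.
\emph{Commun. Appl. Math. Comput. Sci.}, 2010.
\bibitem{GP14} E. Gryazina and B. Polyak. Random sampling: billiard walk algorithm.
\emph{European J. Oper. Res.}, 2014.
\bibitem{GSV05} D. Guo, S. Shamai and S. Verd\'u. Mutual information and minimum
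mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 2005.
\bibitem{JLLV21} H. Jia, A. Laddha, Y. T. Lee and S. Vempala. Reducing isotropy and
volume to KLS. \emph{STOC}, 2021, and later revised versions.
\bibitem{Kla23} B. Klartag. Logarithmic bounds for isoperimetry and slices of convex
sets. \emph{Ars Inveniendi Analytica}, 2023.
\bibitem{KV26} Y. Kook and S. Vempala. Thin-shell stability of Gaussian cooling:
logconcave sampling with sesteric complexity from a cold start.
arXiv:2609.15884, 2026.
\bibitem{LV18} Y. T. Lee and S. Vempala. Convergence rate of Riemannian Hamiltonian
Monte Carlo and faster polytope volume computation. \emph{STOC}, 2018.
\bibitem{LV06} L. Lov\'asz and S. Vempala. Simulated annealing in convex bodies and
an $O^*(n^4)$ volume algorithm. \emph{J. Comput. System Sci.}, 2006.
\bibitem{LV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and
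sampling algorithms. \emph{Random Structures Algorithms}, 2007.
\bibitem{LW22} J. Lu and L. Wang. On explicit $L^2$-convergence rate estimate for
piecewise deterministic Markov processes in MCMC algorithms.
\emph{Ann. Appl. Probab.}, 2022.
\bibitem{MV19} O. Mangoubi and N. Vishnoi. Faster polytope rounding, sampling, and
volume computation via a sub-linear ball walk. \emph{FOCS}, 2019.
\bibitem{MSWW26} S. Mitra, V. Srinivasan, X. Wang and A. Wibisono. Accelerated mixing
time of randomized Hamiltonian Monte Carlo. arXiv:2607.12902, 2026.
\bibitem{OAI26} OpenAI. Subpolynomial query complexity for well-conditioned
log-concave sampling. Preprint, 2026.
\bibitem{PP14} A. Pakman and L. Paninski. Exact Hamiltonian Monte Carlo for truncated
multivariate Gaussians. \emph{J. Comput. Graph. Statist.}, 2014.
\bibitem{Tro11} J. Tropp. User-friendly tail bounds for matrix martingales. Caltech
technical report, 2011.
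\end{thebibliography}

\appendix

\section{Related work}

\paragraph{Reflected dynamics.}
Algorithm~\ref{alg:rhmc} is a version of the billiard walk~\cite{GP14} when $V=0$, and
of exact Hamiltonian Monte Carlo for truncated Gaussians~\cite{PP14} when $q>0$. A
discretized reflective method is analyzed in~\cite{CFPT23}. The accelerated rate in
continuous time is due to Lu and Wang~\cite{LW22}, and to Eberle and
L\"orler~\cite{EL24} in the presence of a boundary. Postponing the check of a distant
facet is the idea behind the fast ball walk of Mangoubi and Vishnoi~\cite{MV19}.
Proposition~\ref{prop:lazy} carries it over to a flow with reflections.

\paragraph{Sampling and volume of convex bodies.}
In the membership oracle model, the line of work begun in~\cite{DFK91} includes
volume algorithms with $\tO(d^4)$ queries~\cite{LV06} and, for well-rounded bodies,
$\tO(d^3)$ queries~\cite{CV18}. See~\cite{JLLV21} for rounding and~\cite{KV26} for recent
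cold-start bounds. For polytopes, Riemannian Hamiltonian Monte Carlo takes
polynomially many steps, each involving linear systems~\cite{LV18,GKV24}. It gives the
volume in time $\tO(m^2d^{\omega-1/3})$~\cite{LV18}, which exceeds $md^3$ for the known
bounds on the matrix multiplication exponent $\omega$.

We borrow the cooling schedule from~\cite{LV06}, rounding with a doubling number of
samples from~\cite{JLLV21}, and the alternation of two groups of particles
from~\cite{GW10}. The entropy identity behind Algorithm~\ref{alg:volume} is
from~\cite{GSV05}.

\paragraph{Oracle complexity for smooth targets.}
Besides~\cite{CCLZ26}, the closest result is~\cite{OAI26}, which needs only $d^{o(1)}$
gradient queries at constant condition number and accuracy. It places no limit on the
computation between queries and does not cover constraints.

\section{Helpful lemmas and conventions}

We use the following known facts.
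\begin{enumerate}
\item[(F1)] \cite{Kla23} Every log-concave $\nu$ on $\R^D$ satisfies
$C_P(\nu)\le C\log(2D)\,\|\Cov\nu\|$.
\item[(F2)] \cite{BL76} If $\nu\propto e^{-W}$ with $\nabla^2W\succ0$, then
$\Var_\nu\varphi\le\E\ip{\nabla\varphi}{(\nabla^2W)^{-1}\nabla\varphi}$. A $t$-strongly
log-concave measure, possibly restricted to a convex set, has $C_P\le1/t$.
\item[(F3)] \cite{LV07} A log-concave random vector $\xi$ satisfies
$\Pp\big(\|\xi\|\ge s(\E\|\xi\|^2)^{1/2}\big)\le e^{1-s}$.
\item[(F4)] \cite{FMW16} If $\nu\propto e^{-\ip gz}$ on a convex subset of $\R^D$, then
$\Var_\nu\ip gz\le D$.
\item[(F5)] \cite{Tro11} Let $F_s$ be adapted $d\times d$ matrices with
$0\preceq F_s\preceq UI$. The probability that $\sum_s\E[F_s\mid\text{past}]\succeq aI$
while $\lambda_{\min}(\sum_sF_s)\le a/2$ is at most $d\,e^{-a/(8U)}$.
\item[(F6)] \cite{CCLY19} Let $u_1,\dots,u_m$ span $\R^D$. With $O(\log 2m)$ computations of
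leverage scores, one finds $w_i\ge0$ with $\sum_iw_i=D$ and
$u_i^\top(\sum_jw_ju_ju_j^\top)^{-1}u_i\le2$ for all $i$. Since $\omega<5/2$~\cite{CW90}, this
takes time $\tO(mD^{3/2})$.
\end{enumerate}

\begin{lemma}\label{lem:slack}
Let $\xi\ge0$ be a log-concave random variable with mean $\bar\xi$. Then
$\Pp(\xi\le u)\le u/\bar\xi$ for $u>0$, and $\Pp(\xi\ge s\bar\xi)\le2^{-s/2}$ for $s\ge2$.
In particular, $\E\xi^2\le C\bar\xi^2$.
\end{lemma}
\begin{proof}
The function $H(u)=-\log\Pp(\xi\ge u)$ is convex, and $H(0)=0$. Gr\"unbaum's inequality
gives $H(\bar\xi)\le1$, so $\Pp(\xi\le u)\le H(u)\le u/\bar\xi$ for $u\le\bar\xi$. Markov's
inequality gives $H(2\bar\xi)\ge\log2$, so $H(s\bar\xi)\ge\frac s2\log2$ for $s\ge2$.
\end{proof}

\paragraph{Failure events.}
Each proof couples the algorithm with an ideal process, in which flows are exact and
samples have their intended laws. The total probability that the coupling fails is
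at most $\delta$ times a polynomial in the problem parameters and in
$\ell:=\log(1/\delta)$. We take $\delta$ to be an inverse polynomial that makes this
at most $\eps/100$ and satisfies $\ell\ge\log(2md)$.

We bound the expected running time up to the first failure. If $\mathcal T$ is this
bound, the algorithm is stopped at time $100\,\mathcal T/\eps$. This adds at most
$\eps/100$ to the error probability and makes the expected running time at most
$2\mathcal T$.

\section{Convergence analysis of the flow}\label{app:flow}

\subsection{Proof of Lemma~\ref{lem:conserve}}
We recall the standard argument~\cite[Chapter 6]{CFS82}. The free flow and the
reflections preserve both the energy and Lebesgue measure. Hence the map from one
collision to the next preserves the flux measure
$|\ip vn|\,\nu(z)\,\rmd S\;\N(0,I)(\rmd v)$. Sublevel sets of the energy are compact,
so this measure is finite on them. Tangential collisions and collisions at
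lower-dimensional faces have flux measure zero. By Poincar\'e recurrence, the flight
times along almost every orbit have an infinite sum. The flow on orbits that meet the
boundary is the suspension of the collision map. This gives invariance and the
collision rate, since $\E\ip vn_+=(2\pi)^{-1/2}$. Reversibility is clear from the
equations of motion.\qed

\subsection{Proof of Theorem~\ref{thm:gap}}
Let $U_t$ be the unitary group of the flow on $L^2(\nu\otimes\N(0,I))$, with
skew-adjoint generator $\cA$. Time reversal shows that $\Q$ is reversible. We have
$\E\cos(s\tau)=(1+s^2/\gamma^2)^{-1}$. So, for a real function $\varphi$ of the
position,
\[
\ip\varphi{\Q\varphi}=\ip\varphi u\ge0,\qquad u:=(1-\gamma^{-2}\cA^2)^{-1}\varphi .
\]
Since $\varphi-u=-\gamma^{-2}\cA^2u$, it follows that
\[
\cE(\varphi):=\ip\varphi{\varphi-\Q\varphi}=\|\varphi-u\|^2+\gamma^{-2}\|\cA u\|^2 .
\]
It remains to show that $\Var_\nu\varphi\le C\,\cE(\varphi)$.

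\paragraph{Smooth potentials.}
First let $\nu\propto e^{-V}$ on $\R^D$, with $V$ smooth and convex and $\nabla^2V$
bounded. Write $\cL=\Delta-\ip{\nabla V}{\nabla}$. For $w\in C_c^\infty(\R^D)$,
\[
\cA w=\ip v{\nabla w},\qquad \cA^2w=v^\top\nabla^2w\,v-\ip{\nabla V}{\nabla w}.
\]
The average of $\cA^2w$ over $v$ is $\cL w$. Bochner's identity and convexity give
$\E\|\nabla^2w\|_F^2\le\|\cL w\|^2$. Together with the Poincar\'e inequality, this yields
\[
\|\cA^2w\|^2=\|\cL w\|^2+2\,\E\|\nabla^2w\|_F^2\le3\|\cL w\|^2,\qquad
\|\cA w\|^2=\E\|\nabla w\|^2\le C_P\|\cL w\|^2 .
\]
By Cauchy--Schwarz,
\[
\ip\varphi{-\cL w}=\ip{\varphi-u}{-\cA^2w}+\ip{\cA u}{\cA w}
\le\sqrt{(3+\gamma^2C_P)\,\cE(\varphi)}\;\|\cL w\| .
\]
The functions $\cL w$ are dense in $L^2_0(\nu)$~\cite{CFM04}. Hence
\begin{equation}\label{eq:smoothgap}
\Var_\nu\varphi\le(3+\gamma^2C_P(\nu))\,\cE(\varphi).
\end{equation}

\paragraph{Polyhedral targets.}
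Let $p=\operatorname{dist}(\cdot,K)^2$, and let $p_k$ be its convolution with a smooth
even probability density supported in $\mathbb B(0,1/k)$. The potentials
$V_k=V+kp_k$ are of the type just treated. Moreover, $e^{-V_k}\to e^{-V}\mathbf 1_K$
almost everywhere, and $e^{-V_k}\le e^{-V-p}$. The function $V+p$ is convex and
coercive, so the normalized measures $\nu_k$ converge to $\nu$ together with their
moments. By (F1) and the choice of $\gamma$, we get
$\limsup_k\gamma^2C_P(\nu_k)\le C$.

Near the relative interior of a facet, $p_k$ depends only on the normal coordinate.
A transversal trajectory spends time $O(k^{-1/2})$ in the layer where $p_k>0$. It
leaves with its normal velocity reversed and its tangential velocity unchanged, up
to $o(1)$. By Lemma~\ref{lem:conserve} and induction on the collisions, the positions
under $V_k$ converge to those of the reflected flow for almost every initial state
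and every time.

For bounded continuous $\varphi$, we have
$\cE(\varphi)=\frac12\E(\varphi(z_\tau)-\varphi(z_0))^2$. So \eqref{eq:smoothgap} passes
to the limit by dominated convergence. Such $\varphi$ are dense in $L^2(\nu)$.\qed

\section{Analysis of the lazy simulation}

\subsection{Proof of Proposition~\ref{prop:lazy}}
A warm start multiplies probabilities and expectations by at most a constant, so we
may assume stationarity. Split $[0,T]$ dyadically until the length $h_0$ satisfies
$Bh_0\le u_0$, and call the resulting intervals \emph{leaves}. There are at most
$1+2BT/u_0$ leaves, on $O(B)$ levels.

\paragraph{Correctness.}
Consider the exact trajectory. For a leaf $I$, Jensen's inequality and stationarity
give
\[
\E\exp\Big(\frac1{h_0}\int_I|\dot c_i|\,\rmd t\Big)\le\E\,e^{|\dot c_i|}\le3 ,
\]
where $\dot c_i=\ip{\nabla c_i(z_t)}{v_t}$. By a union bound, with probability at least
$1-3m(1+2BT/u_0)e^{-B}\ge1-\delta$ we have
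\begin{equation}\label{eq:speed}
\int_I|\dot c_i|\,\rmd t<Bh_0\qquad\text{for all leaves $I$ and all $i$}.
\end{equation}
On this event, each slack varies by less than $Bh$ on a dyadic interval of length $h$.
A constraint discarded at the start of such an interval is not hit during it. By
induction in time, the algorithm follows the exact trajectory.

\paragraph{Cost.}
Constraint $i$ is examined once at the root. It is examined at an interval of length
$h<T$ only if its slack was at most $2Bh$ at the start of the parent interval. This
has probability at most $2Bh/r$, and there are $T/h$ intervals of length $h$. Summing
over levels gives $O(1+B^2T/r)$ examinations in expectation.

If $i$ is retained at a leaf, it is processed once at the start of the leaf and once
after each collision in it. By \eqref{eq:speed}, these collisions take place in
$\{c_i\le2u_0\}$. By Lemma~\ref{lem:conserve} and \eqref{eq:regular}, the expected
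number of collisions in that set during $[0,T]$ is at most
\[
\frac Tr\Big(1+\frac{2(m+D)u_0}r\Big)\le\frac{3T}r .
\]

The proof used $\nu$ only through stationarity and the left-hand sides of
\eqref{eq:regular}. These are linear in $\nu$, which gives the claim for random
potentials.\qed

\subsection{Proof of Theorem~\ref{thm:warm}}\label{app:warm}
Normalize the rows so that $\|a_i\|=1$, and let $c_i(x)=b_i-\ip{a_i}x$. The mean slacks
$\bar c_i=c_i(\mu)$ are at least $\rho$. We claim that $\nu$ is $(\rho/2)$-regular. The
theorem then follows from Theorem~\ref{thm:gap} and \eqref{eq:step}.

The first condition in \eqref{eq:regular} holds because $\ip{a_i}v$ is a standard
Gaussian. Lemma~\ref{lem:slack} gives the second, in the form
$\nu(c_i\le u)\le u/\bar c_i$.

For the third, let $n$ be the outer normal. For any $x_0\in K$, the divergence
theorem applied to $(x-x_0)\nu$ gives
\[
D-\ip g{\mu-x_0}=\int_{\partial K}\ip{x-x_0}n\,\nu\,\rmd S\ge0 .
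\]
Thus $\ip g{\mu-x}\le D$ on $K$. Now let $\chi(s)=\min\{1,(2-s/u)_+\}$, and apply the
divergence theorem to $\chi(c_i(x))(x-\mu)\nu$:
\[
\int_{\partial K}\chi(c_i)\ip{x-\mu}n\,\nu\,\rmd S
=\E\big[\chi(c_i)\,(D+\ip g{\mu-x})\big]+\E\big[\chi'(c_i)\,(c_i-\bar c_i)\big].
\]
The first term on the right is at most $2D\,\nu(c_i\le2u)\le4Du/\rho$. The second is
at most $(\bar c_i/u)\,\nu(c_i\le2u)\le2$. On $\partial K$ we have $\ip{x-\mu}n\ge\rho$.
Therefore
\[
\int_{\partial K\cap\{c_i\le u\}}\nu\,\rmd S\le\frac2\rho\Big(1+\frac{2Du}\rho\Big),
\]
which proves the claim.

If $\nu$ is isotropic, then $1=\Var c_i\le C\bar c_i^2$ by Lemma~\ref{lem:slack}. So we
may take $\lambda=1$ and $\rho=c$.\qed

\subsection{Proof of Theorem~\ref{thm:ridge}}\label{app:ridge}

\paragraph{Piecewise affine losses.}
Replace each $\phi_i$ by its linear interpolant on the grid $\zeta\mathbb Z$, where
$\zeta=\eps/(100m)$. By \eqref{eq:loss}, this changes $f$ by at most $3m\zeta$ everywhere.
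The new target is within $\eps/10$ of the old one in TV, and the start is still warm.
Since the perturbation is bounded, the new Poincar\'e constant is at most $2/\alpha$.
We keep the names $\phi_i$ and $\pi$. The subgradients now satisfy
\begin{equation}\label{eq:loss4}
|\phi_i'(s)-\phi_i'(t)|\le4+|s-t|.
\end{equation}

\paragraph{The slopes concentrate.}
Fix $i$, and let $T=\ip{a_i}X$ with $X\sim\pi$. By Pr\'ekopa's theorem, $T$ has a density
$e^{-W}$ for which $W-\phi_i$ is convex. Let $t_0$ minimize $W$. Then there is a
subgradient $p_i$ of $\phi_i$ at $t_0$ such that
\[
W(t)-W(t_0)\ge\phi_i(t)-\phi_i(t_0)-p_i(t-t_0).
\]
Put $y(t)=(|\phi_i'(t)-p_i|-4)_+$. Suppose that $y=y(t)>0$ and $t>t_0$. By
\eqref{eq:loss4}, we have $t-t_0\ge y$ and $\phi_i'(t-s)-p_i\ge y-s$ for $s\in[0,y]$.
Hence $W(t)-W(t_0)\ge y^2/2$. The case $t<t_0$ is symmetric.

Convexity gives $W(t_0+2s)-W(t_0)\ge2(W(t_0+s)-W(t_0))$. A change of variables then
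shows that $\E\,e^{(W(T)-W(t_0))/2}\le2$. Consequently $\E\,e^{y(T)^2/4}\le2$.

Let $\bar x$ be the first warm draw. Set $\theta_i=\phi_i'(\ip{a_i}{\bar x})$ and
$\psi_i(t)=\phi_i(t)-\theta_it$. With probability $1-\delta$, we have
$|\theta_i-p_i|\le C\sqrt\ell$ for all $i$. We condition on such an $\bar x$. Then, with
$G=C\sqrt\ell$ for a larger constant $C$,
\begin{equation}\label{eq:slope}
\E\exp\big(\psi_i'(\ip{a_i}X)^2/G^2\big)\le2\qquad\text{for all }i .
\end{equation}
In particular, $\E\psi_i'^2\le G^2$.

\paragraph{The lifted target.}
Let $\Lambda=G\sqrt L$. On $z=(x,s)\in\R^{d+m}$, define
\[
E_i=\Lambda s_i-\psi_i(\ip{a_i}x),\qquad c_i=\frac{E_i}{2\Lambda},\qquad
V=\ip{A^\top\theta}x+\Lambda\sum_is_i .
\]
This is a polyhedral target $\nu$ with $q=0$ and size $O(\nnz(A))$. Under $\nu$, we have
$x\sim\pi$, and the $E_i$ are standard exponentials, independent of each other and of
$x$. The second warm draw, together with fresh exponentials, is warm for $\nu$.

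We check that $\nu$ is $r$-regular with $r=1/(2\Lambda)$. Since $\|a_i\|^2\le L$, we have
$\|\nabla c_i\|^2\le\frac14(1+\psi_i'^2/G^2)$. By \eqref{eq:slope},
\[
\E\,e^{|\ip{\nabla c_i}v|}\le2\,\E\,e^{\|\nabla c_i\|^2/2}\le2(2e)^{1/8}<3,\qquad
\E\|\nabla c_i\|\le1 .
\]
Next, $\nu(c_i\le u)\le2\Lambda u$. By the coarea formula and independence, the face
$\{c_j=0\}$ has surface mass $2\Lambda\,\E\|\nabla c_j\|\le2\Lambda$. For $j\ne i$, a
fraction at most $2\Lambda u$ of this mass lies in $\{c_i\le u\}$. Summing over $j$ gives
the third condition.

We now bound the covariance. For a unit vector $(w,w')\in\R^{d+m}$,
\[
\ip wx+\ip{w'}s=F(x)+\frac{\ip{w'}E}\Lambda,\qquad
\nabla F=w+\frac1\Lambda\sum_iw_i'\psi_i'\,a_i .
\]
We have $\E\|\nabla F\|^2\le2\|w\|^2+2(L/\Lambda^2)\sum_iw_i'^2\,\E\psi_i'^2\le2$. So
$\Cov(\nu)\preceq\lambda I$ with $\lambda=4/\alpha+1/\Lambda^2$, and therefore
$\sqrt\lambda/r=O(G\sqrt\kappa)$.

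\paragraph{Hitting times.}
Take $u_0=\min\{r/(m+D),\zeta/\sqrt L\}$. The functions $\ip{a_i}x/\sqrt L$ satisfy the
first condition in \eqref{eq:regular}, so we may add them to the event
\eqref{eq:speed}. On that event, $\ip{a_i}x$ moves by less than $\zeta$ during a leaf.
Only three affine pieces of $c_i$ can then be relevant, and the hitting time is found
by solving three quadratic equations. Processing constraint $i$ thus costs $O(n_i)$.
Theorem~\ref{thm:gap} and \eqref{eq:step} complete the proof.\qed

\section{Proof of Theorem~\ref{thm:volume}, part 1 (sampling and rounding)}\label{app:round}

Let $\nu\propto e^{-\ip gz}$ on a polyhedron in $\R^D$ with $m\ge D$ constraints. Write
$\bar c_i=\E_\nu[b_i-\ip{a_i}z]$ and $\Sigma=\Cov(\nu)$. We call $M\succ0$
\emph{$\lambda$-good}, for $\lambda\ge1$, if
\[
a_i^\top Ma_i\le\bar c_i^2\quad\text{for all }i,\qquad\text{and}\qquad\Sigma\preceq\lambda M .
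\]
Factor $M=SS^\top$ and substitute $z=Sz'$, which takes time $O(mD^{3/2})$. In the new
coordinates, the polyhedron contains the unit ball around the mean, and the covariance
is at most $\lambda I$. By Appendix~\ref{app:warm}, a step of \RHMC\ from a warm start
then costs $\tO(mD\sqrt\lambda)$.

We call a law \emph{nearly warm} for $\nu$ if it is within $\delta$ in TV of a law with
density at most $2\nu$. Let $k=C\ell$.

\subsection{A preconditioner from a few points}

\begin{lemma}\label{lem:john}
From $k$ independent points with a nearly warm law, one can compute in time
$\tO(mD^{3/2})$ a matrix $M$ such that, with probability $1-\delta$,
\[
a_i^\top Ma_i\le\bar c_i^2\quad\text{for all }i,\qquad\tr(M^{-1}\Sigma)\le CD .
\]
In particular, $M$ is $CD$-good.
\end{lemma}
\begin{proof}
Let $\hat c_i$ be the median slack of constraint $i$ over the $k$ points. Under $\nu$, each
of the events $c_i\le\bar c_i/8$ and $c_i\ge8\bar c_i$ has probability at most $1/8$, by
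Lemma~\ref{lem:slack} and Markov's inequality. Under a nearly warm law, each has
probability at most $1/4+\delta$. By Hoeffding's inequality, with probability $1-\delta$
we have $\bar c_i/8\le\hat c_i\le8\bar c_i$ for all $i$.

Apply (F6) to $u_i=a_i/\hat c_i$, and let $M^{-1}=128\sum_iw_iu_iu_i^\top$. Then
$a_i^\top Ma_i\le\hat c_i^2/64\le\bar c_i^2$. By Lemma~\ref{lem:slack},
\[
\tr(M^{-1}\Sigma)=128\sum_iw_i\frac{\Var c_i}{\hat c_i^2}\le CD .\qedhere
\]
\end{proof}

\subsection{Annealing}

\begin{lemma}\label{lem:anneal}
In expected time $\tO(md^2)$, one can produce $2k$ independent uniform points of $P$, up
to a failure event.
\end{lemma}
\begin{proof}
Let $D=d+1$, and let $\nu_\beta\propto e^{-\beta y}$ on
\[
K=\{(x,y): x\in P,\ -y\le x_j\le y\text{ for all }j\}.
\]
This polyhedron has at most $3m$ constraints. For $\beta_0=2D\sqrt d/r_0$, we sample
$\nu_{\beta_0}$ exactly by rejection. Draw $y$ from the Gamma distribution with shape $D$
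and rate $\beta_0$, draw $x$ uniformly from $[-y,y]^d$, and accept if $x\in P$. By
Markov's inequality, the acceptance probability is at least $1/2$.

Let $\beta'=(1-\vartheta)\beta$, where $\vartheta=1/(20\sqrt D(\ell+1))$. Let
$\Phi(\beta)=\log\int_Ke^{-\beta y}$. By (F4), $\Phi''(\beta)=\Var_{\nu_\beta}y\le D/\beta^2$.
Taylor's formula gives
\[
\log\frac{\nu_\beta}{\nu_{\beta'}}
=-\vartheta\beta y+\Phi(\beta')-\Phi(\beta)
\le-\vartheta\beta\,(y-\E_{\nu_\beta}y)+2\vartheta^2D .
\]
By (F3), the right-hand side is at most $1/10$ outside a set of $\nu_\beta$-probability
$\delta$. So $\nu_\beta$ is nearly warm for $\nu_{\beta'}$.

Suppose we hold two groups of $k$ points, all independent with law $\nu_\beta$. Apply
Lemma~\ref{lem:john} to the second group, with target $\nu_{\beta'}$. With the resulting
matrix, run $O(\ell)$ steps of \RHMC\ from each point of the first group. Conditionally on
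the second group, these starting points are independent and nearly warm. So, up to a
failure event, the first group becomes an independent sample from $\nu_{\beta'}$ that
is also independent of the second group.

Now discard the matrix and exchange the roles of the groups. This gives $2k$
independent points with law $\nu_{\beta'}$. The phase costs $\tO(md^{3/2})$.

After $\tO(\sqrt d)$ phases we reach $\beta\le1/(2R)$. The $x$-marginal of $\nu_\beta$ is
proportional to $e^{-\beta\|x\|_\infty}\mathbf 1_P$, so it is at most twice the uniform
density. One more phase, with the uniform distribution on $P$ as the target, finishes
the proof.
\end{proof}

\subsection{Rounding}
From now on $\nu$ is uniform on $P$.

\begin{lemma}\label{lem:round}
In expected time $\tO(md^2)$, one can produce a $C\ell^2$-good matrix and a uniform
point independent of it, up to a failure event.
\end{lemma}
\begin{proof}
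Use $k$ of the points from Lemma~\ref{lem:anneal} to compute $M_0$ by
Lemma~\ref{lem:john}. For $j=1,\dots,\lceil\log_2d\rceil$, we construct a matrix $M_j$
that is $\lambda_j$-good, where $\lambda_j=C\ell^2\max(1,d/2^j)$.

Stage $j$ takes two unused uniform points, which are independent of $M_0$ and $M_{j-1}$.
From them it runs two independent stationary chains, preconditioned by $M_{j-1}$. It
records both chains every $O(\ell)$ steps, so that the recorded pairs $(X_s,X_s')$ form a
Markov chain whose kernel has norm at most $\delta$ on $L^2_0(\nu\otimes\nu)$. Put
\[
\xi_s=X_s-X_s',\qquad\hat\Sigma=\frac1n\sum_{s=1}^n\xi_s\xi_s^\top,\qquad
M_j=\frac{\hat\Sigma+M_0}{C\ell^2},\qquad n=C2^j\ell^3 .
\]
By Lemma~\ref{lem:slack}, $|\ip{a_i}{\xi_s}|\le C\ell\,\bar c_i$ for all $i$ and $s$, up to a
failure event. Hence $a_i^\top M_ja_i\le\bar c_i^2$.

To bound $\Sigma$, let $a=d/2^j$ and $H=\Sigma+aM_0$. Then
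$\tr(H^{-1}\Sigma)\le\tr(M_0^{-1}\Sigma)/a\le C2^j$. By (F3), the event
$\mathcal G_s=\{\xi_s^\top H^{-1}\xi_s\le C2^j\ell^2\}$ has probability at least $1-\delta$.
Define
\[
F_s=H^{-1/2}\big(\xi_s\xi_s^\top\mathbf 1_{\mathcal G_s}+aM_0\big)H^{-1/2},
\qquad 0\preceq F_s\preceq UI,\qquad U=C2^j\ell^2 .
\]
We have $\E\xi_s\xi_s^\top=2\Sigma$. By Cauchy--Schwarz and (F3), the truncation removes
at most $C\sqrt\delta\,\Sigma$ from this mean. So $\E F_s\succeq I$.

The bound on the kernel gives
\[
\E\big\|\E[F_s\mid\text{past}]-\E F_s\big\|_F^2\le\delta^2dU^2 .
\]
Up to a failure event, all the conditional means are therefore at least $I/2$. By (F5)
and the choice of $n$, we get $\sum_sF_s\succeq\frac n4I$, again up to a failure event.
This gives
\[
\Sigma\preceq H\preceq4(\hat\Sigma+aM_0)\preceq\lambda_jM_j .
\]

The chains in stage $j$ cost $\tO\big(2^j\cdot md\sqrt{d/2^{j-1}}\big)\le\tO(md^2)$. The
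linear algebra costs no more than this. The stages use $O(\log2d)$ of the $k$ remaining
uniform points, so at least one is left over.
\end{proof}

To finish part 1, run \RHMC\ from the leftover point with the final matrix, and output
its state every $O(\log(1/\eps))$ steps. Conditionally on the matrix, this is a
stationary chain whose kernel has norm at most $\eps$ on $L^2_0(\nu)$. Each output costs
$\tO(md)$.\qed

\section{Proof of Theorem~\ref{thm:volume}, part 2 (volume)}\label{app:volume}

Apply Lemma~\ref{lem:round} and change coordinates. This multiplies the volume by a
known determinant. By (F1), we may now assume that
\[
\mathbb B(\mu,1)\subseteq P,\qquad C_P(\nu)\le\lambda,\qquad1\le\lambda=\tO(1),
\]
and that we hold a uniform point $X_0$. In particular, $\Cov(\nu)\preceq\lambda I$.

For $t>0$, let $X\sim\nu$ and $Y=X+Z/\sqrt t$, with $Z$ an independent standard Gaussian.
Given $Y$, the law of $X$ is $\nu_Y\propto e^{-t\|x-Y\|^2/2}\mathbf 1_P$. Let $\mu_Y$ and
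$\Sigma_Y$ be its mean and covariance. By (F2), $C_P(\nu_Y)\le1/t$ and
$\Sigma_Y\preceq I/t$. Put $e=X-\mu_Y$. The function $\mmse(t)=\E\|e\|^2$ is
nonincreasing, and
\begin{equation}\label{eq:mmse}
\mmse(t)\le\min\Big(\lambda d,\frac dt\Big)\le\frac{2\lambda d}{1+t}.
\end{equation}

\subsection{The volume as an integral}

\begin{lemma}\label{lem:entropy}
If $T\ge Cd^3/\eps^4$, then
\[
\Big|\frac12\int_0^T\mmse(t)\,\rmd t+\frac d2\log\frac{2\pi e}T-\log\vol(P)\Big|\le\frac\eps{10}.
\]
\end{lemma}
\begin{proof}
Take $t=T$. The identity of~\cite{GSV05} states that the mutual information of $X$ and
$Y$ is $\frac12\int_0^T\mmse$. So the first two terms add up to the differential entropy
$\mathsf h(Y)$. Adding independent noise does not decrease entropy, so
$\mathsf h(Y)\ge\mathsf h(X)=\log\vol(P)$.

For the upper bound, let $\|\cdot\|_P$ be the gauge of $P-\mu$. Let $s=\eps/(40d)$ and
$\Psi(y)=(\|y-\mu\|_P-1)_+/s$. Then
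\[
\int e^{-\Psi}=\vol(P)\int_0^\infty(1+su)^de^{-u}\,\rmd u\le\frac{\vol(P)}{1-sd}.
\]
Since $\mathbb B(\mu,1)\subseteq P$, we have $\Psi(Y)\le\|Z\|/(s\sqrt T)$. Gibbs' inequality
now gives
\[
\mathsf h(Y)\le\log\int e^{-\Psi}+\E\Psi(Y)\le\log\vol(P)+2sd+\frac{\sqrt d}{s\sqrt T}.
\]
Each of the last two terms is at most $\eps/20$.
\end{proof}

\subsection{The variance of one term}

\begin{lemma}\label{lem:variance}
Given $Y$, obtain $X'$ from $X$ by a $\nu_Y$-reversible kernel whose norm on
$L^2_0(\nu_Y)$ is at most $\delta\le1/d$. Then $\Delta=\frac12\|X-X'\|^2$ satisfies
\[
|\E\Delta-\mmse(t)|\le\delta\,\mmse(t),\qquad\Var\Delta\le\frac{C\lambda^2d}{t(1+t)} .
\]
\end{lemma}
\begin{proof}
Let $e'=X'-\mu_Y$. It has the same law as $e$, and
$\Delta=\frac12\|e\|^2+\frac12\|e'\|^2-\ip e{e'}$. Applying the bound on the kernel to the
coordinates of $e$ gives $|\E\ip e{e'}|\le\delta\,\mmse(t)$. This is the first claim.

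The Poincar\'e inequality for $\nu_Y$ gives
\begin{equation}\label{eq:condvar}
\Var(\|e\|^2\mid Y)\le\frac4t\tr\Sigma_Y .
\end{equation}
Now apply the bound on the kernel to the entries of $ee^\top$. Using \eqref{eq:condvar}
and $\Sigma_Y\preceq I/t$, we get
\[
\E[\ip e{e'}^2\mid Y]\le\|\Sigma_Y\|_F^2+\delta\,\E[\|e\|^4\mid Y]\le\frac Ct\tr\Sigma_Y .
\]
By \eqref{eq:mmse}, $\E\ip e{e'}^2$ is within the claimed bound. It remains to bound
$\Var\|e\|^2$.

\emph{Case $t\le1$.} The Jacobian of $y\mapsto\mu_y$ is $t\Sigma_y$, which lies between
$0$ and $I$. Regard $e$ as a function of the independent pair $(X,Z)$. Its Jacobian in
$X$ has norm at most $1$, and its Jacobian in $Z$ has norm at most $t^{-1/2}$. The
tensorized Poincar\'e inequality gives
\[
\Var\|e\|^2\le4\Big(\lambda+\frac1t\Big)\mmse(t)\le\frac{8\lambda^2d}t .
\]

\emph{Case $t\ge1$.} Let $e^{-W}$ be the density of $Y$. Then $\nabla W(y)=t(y-\mu_y)$ and
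$\nabla^2W=tI-t^2\Sigma_y$. So $0\preceq\nabla^2W\preceq tI$, and integration by parts gives
$\E\|\nabla W\|^2=\E\tr\nabla^2W\le td$. Apply (F2) to $W+\iota\|y\|^2$ and let
$\iota\downarrow0$. This gives
\[
\Var\|\nabla W\|^2\le4\,\E\ip{\nabla^2W\,\nabla W}{\nabla W}\le4t^2d .
\]
Next, we have
\[
\tr\Sigma_Y=\frac{\E[\|Z\|^2\mid Y]}t-\frac{\|\nabla W(Y)\|^2}{t^2}.
\]
The two terms have variances at most $2d/t^2$ and $4d/t^2$. So
$\Var(\tr\Sigma_Y)\le12d/t^2$. Adding the mean of \eqref{eq:condvar} gives
$\Var\|e\|^2\le16d/t^2$.
\end{proof}

\subsection{Analysis of Algorithm~\ref{alg:volume}}
Let $J$ be the first index with $t_J\ge Cd^3/\eps^4$. Then $\eta J=O(\log(d/\eps))$. Put
$h_j=t_j-t_{j-1}$, so that
\[
h_1=\eta,\qquad h_{j+1}=(1+\eta)h_j,\qquad h_j\le\eta(1+t_j),\qquad t_j\ge j\eta .
\]
By Theorem~\ref{thm:gap}, $O(\ell)$ posterior steps suffice for Lemma~\ref{lem:variance}
to apply to $\Delta_j=\frac12\|X_j-X_j'\|^2$. The logarithm of the output is
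$\frac12\sum_jh_j\Delta_j+\frac d2\log(2\pi e/t_J)$.

\paragraph{Bias.}
By \eqref{eq:mmse}, $\sum_jh_j\mmse(t_j)\le2\lambda d\eta J$. Monotonicity and summation
by parts give
\begin{align*}
0\le\int_0^{t_J}\mmse-\sum_jh_j\mmse(t_j)
&\le\sum_jh_j\big(\mmse(t_{j-1})-\mmse(t_j)\big)\\
&\le\eta\lambda d+\eta\sum_jh_j\mmse(t_j)=\tO(\eta d).
\end{align*}
Replacing $\mmse(t_j)$ by $\E\Delta_j$ adds an error of $\tO(\delta d)$.

\paragraph{Variance.}
Given the chain $(X_j)$, the $\Delta_j$ are independent, and the conditional mean of
$\Delta_j$ depends only on $X_j$. By Theorem~\ref{thm:gap}, the correlation of $\Delta_i$ and
$\Delta_j$ is at most $(1-c)^{|i-j|}$. Hence
\[
\Var\sum_jh_j\Delta_j\le C\sum_jh_j^2\Var\Delta_j
\le C\lambda^2d\eta^2\sum_{j=1}^J\Big(1+\frac1{j\eta}\Big)=\tO(\eta d).
\]
Choose $\eta=\eps^2/d$, divided by a large enough polylogarithmic factor. By
Lemma~\ref{lem:entropy} and Chebyshev's inequality, the logarithm of the output is within
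$\eps/2$ of $\log\vol(P)$ with probability at least $9/10$. Including the failure
events, the output lies in $(1\pm\eps)\vol(P)$ with probability at least $3/4$.

\paragraph{Cost.}
Each step of the uniform chain costs $\tO(md)$. Given $Y_j$, the point $X_j$ has law
$\nu_{Y_j}$. The mixture of these laws is $\nu$, which is $\frac12$-regular by
Appendix~\ref{app:warm}. By the last assertion of Proposition~\ref{prop:lazy}, the $j$-th
posterior chain has expected cost $\tO(md(1+t_j^{-1/2}))$. Finally,
\[
\sum_{j=1}^J\big(1+t_j^{-1/2}\big)\le J+2\sqrt{J/\eta}=\tO(d/\eps^2).
\]
The total expected time is $\tO(md^2/\eps^2)$.\qed

\end{document}
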